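\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\F{{\bf F}}
\def\PA{{\widehat A}}
\def\PB{{\widehat B}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\dra{\dashrightarrow}
\def\tto{\twoheadrightarrow}
\def\isom{\simeq}
\def\eps{\varepsilon}
\def\subset{\subseteq}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\core}{core}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}
\newtheorem{qu}[lemm]{Question}

\begin{document}
\title[Vanishing Euler characteristic and solvable covers]{Vanishing holomorphic Euler characteristic and solvable covers of abelian varieties}
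\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem, in all dimensions, for smooth complex projective varieties $X$ of general type and of maximal Albanese dimension with $\chi(X,\omega_X)=0$. Such a variety is fibered in primitive ones. We show that the Albanese mapping of a primitive variety is solvable by radicals and has degree bounded in terms of the dimension. Conversely, every finite solvable group embeds in the monodromy group of such a mapping. We also classify the minimal primitive varieties: up to abelian \'etale covers, they are the analogues, over arbitrary finite fields, of the Ein--Lazarsfeld example. Finally, we prove that primitive varieties have virtually abelian algebraic fundamental group. Hence Koll\'ar's conjectured inequality $\chi(X,\omega_X)>0$ holds for varieties of general type and of maximal Albanese dimension with large algebraic fundamental group.
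\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of {\em maximal Albanese dimension}: its Albanese mapping $a_X:X\to\Alb(X)$ is generically finite onto its image. We write $\chi(X)$ for $\chi(X,\omega_X)$.

Generic vanishing gives $\chi(X)\ge0$ (\cite{gl1}), and Koll\'ar conjectured that the inequality is strict when $X$ is of general type (\cite{ko2}, 18.12.1). Ein and Lazarsfeld proved this when $a_X$ is birational onto its image. They also found a counterexample, a $(\Z/2\Z)^2$-cover of a product of three elliptic curves (\cite{el}).

The problem of describing all counterexamples was taken up by Chen, Debarre, and Jiang in \cite{cdj}. They showed that $\Alb(X)$ must have at least three simple factors, and they solved the problem for threefolds. Chen and Jiang extended the solution to all $X$ for which there are exactly three simple factors (\cite{cj}).

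In general, the question reduces to {\em primitive} varieties, for which $\chi$ vanishes on $X$ but on no smaller fiber (Definition \ref{prim}). Debarre, Jiang, and Lahoz studied in \cite{djl} the primitive varieties which are also {\em minimal}, in the sense that $a_X$ factors through no other variety of general type. They proved that these are, up to \'etale covers, quotients of products of Galois covers of simple abelian varieties. They deduced constraints on $\deg(a_X)$, and constructed examples with group $(\Z/p\Z)^2$ for all primes $p$.

Our main result needs no minimality assumption and no bound on the number of simple factors: {\em the Albanese mapping of a primitive variety has solvable monodromy group, and its degree is bounded in terms of the number of simple factors of $\Alb(X)$} (Theorem \ref{main}). Thus every counterexample to Koll\'ar's conjecture of maximal Albanese dimension is fibered in varieties whose function fields are solvable by radicals over those of abelian varieties.

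The word ``solvable'' cannot be improved upon. In \S\ref{sex}, we show that the Ein--Lazarsfeld construction can be iterated, and we obtain that {\em a finite group embeds in the monodromy group of the Albanese mapping of a primitive variety if and only if it is solvable} (Theorem \ref{univ}). In particular, the Albanese mapping of a primitive variety need not be Galois, and the product structure of \cite{djl} does not extend to all primitive varieties.

In \S\ref{smin}, we finish the classification begun in \cite{djl}: {\em the minimal primitive varieties are, up to abelian \'etale covers, explicit $\F_q^2$-covers of products of $q+1$ simple abelian varieties} (Theorem \ref{min}). The case $q=2$ is the Ein--Lazarsfeld example. Every counterexample has a fiber which, after an abelian \'etale cover, dominates one of these varieties (Corollary \ref{minor}).

In \S\ref{spi}, we come back to the setting of Koll\'ar's conjecture, which concerns fundamental groups. We prove that {\em the algebraic fundamental group of a primitive variety is virtually abelian} (Theorem \ref{pi}). It follows that {\em a variety of general type and of maximal Albanese dimension with large algebraic fundamental group satisfies $\chi(X)>0$} (Corollary \ref{large}).

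The proofs have two ingredients. The first is a translation of the condition $\chi(X)=0$ into a condition on the monodromy representation of $a_X$ (Theorem \ref{crit}). It is an equivariant form of arguments from \cite{el} and \cite{cdj}, and is close to the decomposition theorem of \cite{cj}. The second is a theorem on kernels of constituents of permutation characters (Proposition \ref{kernel}).

We do not obtain a list of all primitive varieties. Nor do we decide the conjecture of \cite{cdj}, \S7, which asks for an isotrivial fibration, or a fibration with fibers of Euler characteristic $0$, on an \'etale cover of $X$ itself.

All varieties and representations are complex.

\section{Notation and preliminaries}\label{notpre}

Throughout, $X$ is a smooth projective variety and $f:X\to A$ is a morphism to an abelian variety which is generically finite onto its image $Z$. We let $A_f$ be the neutral component of the stabilizer of $Z$ in $A$, so that $A_f=A$ when $f$ is surjective. Simple abelian varieties are non-zero. For a subgroup $H$ of a group $G$, we denote by $\core(H)$ the largest normal subgroup of $G$ contained in $H$.

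\subsection{Generic vanishing}
For a coherent sheaf $\cF$ on $A$, set $\PA=\Pic^0(A)$ and
$$V_i(\cF)=\{P\in\PA\mid H^i(A,\cF\otimes P)\ne0\}.$$
The sheaf $\cF$ is a {\em GV-sheaf} if $V_i(\cF)$ has codimension $\ge i$ for all $i$. In that case, $\chi(A,\cF)=h^0(A,\cF\otimes P)\ge0$ for $P$ general. Direct summands of GV-sheaves are GV-sheaves. We use the following facts.

\subsubsection{}\label{gv1} Let $g:Y\to B$ be a morphism from a smooth projective variety to an abelian variety and let $Q\in\Pic^0(Y)$ be a torsion point. The sheaves $R^jg_*(\omega_Y\otimes Q)$ are GV-sheaves (\cite{hac}; \cite{hp}, Theorem 2.2) and are torsion-free on $g(Y)$ (\cite{ko1}, Theorem 2.1). In particular, they vanish for $j>0$ if $g$ is generically finite.

\subsubsection{}\label{gv2} The components of $V_i(f_*\omega_X)$ are torsion translates of abelian subvarieties of $\PA$ (\cite{gl2}, \cite{sim}).

\subsubsection{}\label{gv3} If $\cF$ is a non-zero GV-sheaf, $V_0(\cF)$ is non-empty, and a component of $V_0(\cF)$ of codimension $k$ is also a component of $V_k(\cF)$ (\cite{hac}; \cite{pp}, Proposition 3.15).

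\subsection{Monodromy}\label{mono}
Let $G$ be the Galois group of the Galois closure of $\C(X)/\C(Z)$ and let $H\subset G$ be the subgroup fixing $\C(X)$. We call $G$ the {\em monodromy group} of $f$. It acts faithfully and transitively on $\Omega:=G/H$. A {\em constituent} is an irreducible representation $\tau$ of $G$ which occurs in $\C[\Omega]$; equivalently, $\tau^H\ne0$.

Choose a smooth projective model $\widetilde X$ of the Galois closure on which $G$ acts and which maps to $X$. Let $\widetilde f:\widetilde X\to A$ be the induced morphism, and let $U\subset Z$ be a smooth dense open subset over which $\widetilde f$ is finite \'etale. We have a surjection $\pi_1(U)\tto G$.

Let $K\subset A_f$ be an abelian subvariety. For $z\in Z$ very general, set $U_z=U\cap(z+K)$ and define
\begin{align*}
G_K&=\text{image of }\pi_1(U_z)\text{ in }G,\\
N_K&=\text{image of }\Ker\bigl(\pi_1(U_z)\to\pi_1(z+K)\bigr)\text{ in }G.
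\end{align*}
The pair $(Z,U)$ is topologically locally trivial over a dense open subset of $Z/K$ (\cite{ver}). Hence $G_K$ and $N_K$ are {\em normal} in $G$ and do not depend on the choices. The group $G_K/N_K$ is abelian.

We denote by $X_K$ a component of $f^{-1}(z+K)$. It is smooth and generically finite onto $z+K$, and it is of general type if $X$ is. These components correspond to the orbits of $G_K$ on $\Omega$.

\subsubsection{}\label{m1} Assume that $f$ is surjective. The coset $z+K$ misses the $K$-invariant branch divisors. It meets each of the others, generically transversally. Therefore, {\em $N_K$ is the normal subgroup generated by the inertia groups of the prime divisors of $A$ which are not $K$-invariant.} If moreover $f=a_X$, then $f$ factors through no non-trivial isogeny, so $G=HN_A$.

\subsubsection{}\label{m2} If $K'\subset K$, the group $N_{K'}$ can be computed on the cover of $z+K$. Applying \ref{m1} to a coset of $K_1+K_2$, we get
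$$N_{K_1+K_2}=N_{K_1}N_{K_2}$$
for all abelian subvarieties $K_1,K_2\subset A_f$. So each irreducible representation $\tau$ of $G$ determines a largest abelian subvariety
$$K(\tau)\subset A_f\quad\text{such that}\quad N_{K(\tau)}\subset\Ker(\tau).$$
When $f$ is surjective, $K(\tau)$ is the neutral component of the common stabilizer of the prime divisors along which $\tau$ ramifies.

\subsubsection{}\label{m3} {\em The variety $X$ is of general type if and only if $N_S\ne1$ for all simple $S\subset A_f$.} Indeed, $N_S=1$ means that the fibers $X_S$ are birational to \'etale covers of $S$. Conversely, if $X$ is not of general type, there is such an $S$ by \cite{kaw}, Theorem 13.

\section{The Euler characteristic and the monodromy}\label{scrit}

The vanishing of $\chi$, for $X$ and for all its fibers $X_K$, can be read off from the constituents.

\begin{theo}\label{crit}
We have $\chi(X)=0$ if and only if $K(\tau)\ne0$ for all constituents $\tau$.

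More generally, for an abelian subvariety $K\subset A_f$, we have $\chi(X_K)=0$ if and only if $K(\tau)\cap K$ has positive dimension for all constituents $\tau$.
\end{theo}

\begin{proof}
Decompose $\widetilde f_*\omega_{\widetilde X}=\bigoplus_\tau\tau\otimes\cF_\tau$, where $\tau$ runs over the irreducible representations of $G$. Each $\cF_\tau$ is a non-zero GV-sheaf (\ref{gv1}). Since $f_*\omega_X=(\widetilde f_*\omega_{\widetilde X})^H$, we have
\begin{equation}\label{sum}
\chi(X)=\sum_\tau\dim(\tau^H)\,\chi(A,\cF_\tau),
\end{equation}
and all terms are non-negative. For the first assertion, it is enough to prove that $\chi(A,\cF_\tau)=0$ if and only if $K(\tau)\ne0$.

Assume $K:=K(\tau)\ne0$, and let $Y$ be a desingularization of $\widetilde X/\Ker(\tau)$. The fibers $Y_K$ are birational to \'etale covers of $K$. If the restriction of $P\in\PA$ to $K$ is not torsion, $\omega_Y\otimes P$ has no non-zero sections on these fibers, hence none on $Y$. Thus $\chi(Y)=0$, and (\ref{sum}) applied to $Y$ gives $\chi(A,\cF_\tau)=0$.

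Assume conversely $\chi(A,\cF_\tau)=0$. By \ref{gv3}, the locus $V_k(\cF_\tau)$ has a component of codimension $k$ for some $k>0$. It is also a component of $V_k(\widetilde f_*\omega_{\widetilde X})$. By \ref{gv2}, we can write it as $Q\otimes p^*\PB$, where $Q$ is torsion and $p:A\tto B$ is the quotient by an abelian subvariety $K$ of dimension $k$.

The sheaves $R^jp_*(\cF_\tau\otimes Q)$ are direct summands of $R^j(p\circ\widetilde f)_*(\omega_{\widetilde X}\otimes\widetilde f^*Q)$. They are therefore GV-sheaves, torsion-free on $p(Z)$. For $P\in\PB$ general, the Leray spectral sequence gives
$$0\ne H^k(A,\cF_\tau\otimes Q\otimes p^*P)=H^0(B,R^kp_*(\cF_\tau\otimes Q)\otimes P).$$
So $R^kp_*(\cF_\tau\otimes Q)$ is non-zero at a general point $b$ of $p(Z)$. The fiber $\widetilde X_b$ must then have dimension $k$, hence $K\subset A_f$. By base change and Serre duality, the dual of $\tau$ occurs in $H^0(\widetilde X_b,\widetilde f^*Q^{-1})$.

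The elements of this space are flat for the unitary connection on $Q^{-1}$. This connection has trivial holonomy along loops which are contractible in $z+K$, so $N_K$ acts trivially on these sections. Therefore $N_K\subset\Ker(\tau)$ and $K(\tau)\ne0$.

For the second assertion, note that $G$ permutes transitively the orbits of $G_K$ on $\Omega$. The restriction of a constituent $\tau$ to $G_K$ therefore contains a constituent $\tau'$ of $X_K\to z+K$, and every $\tau'$ arises in this way. If $K'\subset K$, the group $N_{K'}$ is normal in $G$, so it acts trivially on $\tau'$ if and only if it acts trivially on $\tau$. Thus $K(\tau')$ is the neutral component of $K(\tau)\cap K$, and we apply the first assertion to $X_K$.
\end{proof}

\begin{defi}\label{prim}
The morphism $f:X\to A$ is {\em primitive} if it is surjective, $\chi(X)=0$, and $\chi(X_K)>0$ for all abelian subvarieties $K\subsetneq A$. A {\em primitive variety} is a smooth projective variety of general type and of maximal Albanese dimension whose Albanese mapping is primitive.
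\end{defi}

The reduction in item a) below goes back to \cite{cj}.

\begin{prop}\label{red}
{\rm a)} We have $\chi(X)=0$ if and only if $X_K\to z+K$ is primitive for some abelian subvariety $K\subset A_f$.

{\rm b)} Assume that $f$ is surjective and $\chi(X)=0$. Then $f$ is primitive if and only if $A$ is generated by those $K(\sigma)$, for $\sigma$ a constituent, which are simple.

{\rm c)} If $f$ is primitive, $\Alb(X)\to A$ is an isogeny and $a_X$ is primitive.

{\rm d)} If $f$ is primitive and $X'\to X$ is a connected \'etale cover, $X'\to A$ is primitive.
\end{prop}

\begin{proof}
By Theorem \ref{crit}, $\chi(X_K)=0$ implies $\chi(X)=0$, and the converse holds for $K=A_f$. To get a), take $K$ minimal such that $\chi(X_K)=0$.

Assume that $f$ is primitive, and let $K$ be a maximal proper abelian subvariety of $A$. There is a constituent $\sigma$ such that $K(\sigma)\cap K$ is finite. Since $K(\sigma)\ne0$, it is isogenous to the simple abelian variety $A/K$, and it is not contained in $K$. Hence the simple $K(\sigma)$ generate $A$. Conversely, if they do, any $K\subsetneq A$ has finite intersection with one of them, so $\chi(X_K)>0$. This proves b).

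For c), apply a) to $a_X$. We get an abelian subvariety $K\subset\Alb(X)$ with $\chi(X_K)=0$. Its image $K'$ in $A$ has the same dimension, so $X_K$ is one of the fibers $X_{K'}$. Hence $K'=A$. Then $a_X(X)$ is a translate of $K$, and $K=\Alb(X)$. Finally, $a_X$ and $f$ have the same fibers $X_K$.

For d), we have $\chi(X')=0$. Moreover, $X'_K$ is an \'etale cover of $X_K$, so $\chi(X'_K)>0$ for $K\ne A$.
\end{proof}

\begin{rema}
In \cite{cj} and \cite{djl}, primitivity is defined by testing all subvarieties through a general point. If a desingularization of a subvariety through a very general point has $\chi=0$, that subvariety is fibered, by item a), in fibers $X_K$ with $\chi(X_K)=0$. So it is enough to test these fibers.
\end{rema}

\section{The structure of primitive varieties}\label{smain}

Here is our main theorem.

\begin{theo}\label{main}
Let $f:X\to A$ be a primitive morphism and let $s$ be the number of simple factors of $A$.
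\begin{itemize}
\item[{\rm a)}] The monodromy group of $f$ is solvable.
\item[{\rm b)}] The degree of $a_X$ is at most $2^{s(s-1)}$.
\end{itemize}
\end{theo}

In particular, in each dimension, the Albanese mappings of primitive varieties have only finitely many possible monodromy groups. For arbitrary varieties, we get the following statement. Its case $G=1$ is the theorem of Ein and Lazarsfeld quoted in the introduction.

\begin{coro}
Let $X$ be of general type, and let $f:X\to A$ be generically finite onto its image. If the monodromy group of $f$ has no non-trivial solvable normal subgroup, then $\chi(X)>0$.
\end{coro}

\begin{proof}
If $\chi(X)=0$, take $K$ as in Proposition \ref{red}.a). The normal subgroup $G_K$ acts on each of its orbits through a solvable group, hence is solvable. It is non-trivial by \ref{m3}.
\end{proof}

The proof of the theorem rests on a result about finite groups. For the regular representation, Broline proved that minimal kernels are nilpotent (\cite{isa}, Chapter 12). Nilpotency fails for general permutation representations (Remark \ref{rex}), but solvability holds.

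\begin{prop}\label{kernel}
Let $G$ be a finite group and let $H$ be a subgroup with $\core(H)=1$. Let $L$ be minimal, for inclusion, among the kernels of the irreducible constituents of $\C[G/H]$. Then $L$ is solvable.
\end{prop}

We need to know that the product of two vectors cannot cancel along non-abelian simple factors. This is proved by partial transposition, a device borrowed from quantum information theory (\cite{per}).

\begin{lemm}\label{ppt}
Let $\Gamma=\Gamma_0\times T_1\times\dots\times T_t$, where $\Gamma_0$ is a finite group and the $T_i$ are non-abelian finite simple groups. Let $\mu=\mu_0\boxtimes\dots\boxtimes\mu_t$ and $\nu=\nu_0\boxtimes\dots\boxtimes\nu_t$ be irreducible representations of $\Gamma$, and set $J=\{i\ge1\mid\mu_i\ne1\}$. Let $e_i$ be the projector onto the $T_i$-invariants of $\mu\otimes\nu$. Then
$$\prod_{i\in J}(1-e_i)\,(v\otimes w)\ne0$$
for all non-zero $v\in\mu$ and $w\in\nu$.
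\end{lemm}

\begin{proof}
Choose invariant Hermitian metrics. For $i\in J$, the operator $e_i$ only acts on the factor $\mu_i\otimes\nu_i$. It is zero unless $\nu_i$ is dual to $\mu_i$. In that case, in dual orthonormal bases,
$$e_i=\frac1{d_i}\sum_{a,b}E_{ab}\otimes E_{ab},$$
where the $E_{ab}$ are the elementary matrices and $d_i=\dim(\mu_i)$. We have $d_i\ge2$, because $T_i$ is perfect.

Choose any orthonormal bases in the other $\nu_i$, and use the product basis on $\nu$. For an operator $P$ on $\mu\otimes\nu$, let $P'$ be the operator obtained by transposing in the second factor. Then
$$\langle P(v\otimes w),v\otimes w\rangle=\langle P'(v\otimes\overline w),v\otimes\overline w\rangle,$$
as one checks on operators $P_1\otimes P_2$.

Take $P=\prod_{i\in J}(1-e_i)$. The $e_i$ act on distinct tensor factors, so $P'=\prod_{i\in J}(1-e'_i)$. Each $e'_i$ is either $0$ or $\frac1{d_i}\sum E_{ab}\otimes E_{ba}$, which is $1/d_i$ times a Hermitian involution. Hence $P'$ is positive definite and $P(v\otimes w)\ne0$.
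\end{proof}

\begin{proof}[Proof of Proposition \ref{kernel}]
Take a counterexample with $[G:H]$ minimal, and write $L=\Ker(\sigma)$, with $\sigma$ a constituent. Let $R$ be the last term of the derived series of $L$. It is non-trivial, perfect, and normal in $G$; in particular, $R\not\subset H$. We will construct a faithful constituent, which contradicts the minimality of $L$.

\medskip\noindent{\bf Step 1.} {\em If $N\ne1$ is normal in $G$ and contained in $L$, then $R\subset\core(HN)$.}

The constituents of $\C[G/HN]$ are the constituents of $\C[G/H]$ which are trivial on $N$, and $\sigma$ is one of them. So $L/\core(HN)$ is a minimal kernel for the faithful action of $G/\core(HN)$ on $G/HN$. Since $HN\ne H$, this group is solvable, which proves the claim.

This has two consequences.
\begin{itemize}
\item If a constituent $\tau$ is non-trivial on $R$, then $\Ker(\tau)\cap L=1$. Otherwise, apply Step 1 to $N=\Ker(\tau)\cap L$.
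\item The center $N$ of $L$ is trivial. Otherwise, $R\subset(H\cap L)N$, hence $R=[R,R]\subset H$.
\end{itemize}

\medskip\noindent{\bf Step 2.} {\em Construction of two representations of a normal subgroup.}

Let $C$ be the product of the minimal normal subgroups of $G$ which are not contained in $L$. Each of them meets $L$ trivially, hence centralizes $L$. So $C\cap L$ is central in $L$, hence trivial. Write $C=V\times T_1\times\dots\times T_t$, with $V$ abelian and the $T_i$ simple and non-abelian. Set
$$\Gamma=RC=R\times V\times T_1\times\dots\times T_t,\qquad H_0=H\cap\Gamma.$$

Since $\sigma^H\ne0$, the restriction of $\sigma$ to $\Gamma$ has an irreducible summand
$$\mu=1\boxtimes\xi\boxtimes\mu_1\boxtimes\dots\boxtimes\mu_t$$
with a non-zero $H_0$-fixed vector $v$. A normal subgroup of $G$ which acts trivially on $\mu$ acts trivially on the irreducible representation $\sigma$. Hence {\em $\mu$ is non-trivial on every minimal normal subgroup of $G$ not contained in $L$.}

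The group $R$ acts non-trivially on $\Gamma/H_0V$. Otherwise $R\subset H_0V$ and, since $V$ is central in $\Gamma$, we would get $R=[R,R]\subset H_0$. So $\Gamma$ has an irreducible representation
$$\nu=\lambda\boxtimes1\boxtimes\nu_1\boxtimes\dots\boxtimes\nu_t,\qquad\lambda\ne1,$$
with a non-zero $H_0$-fixed vector $w$.

\medskip\noindent{\bf Step 3.} {\em There is a faithful constituent.}

With the notation of Lemma \ref{ppt}, the vector $\prod_{i\in J}(1-e_i)(v\otimes w)$ is non-zero. It is fixed by $H_0$, because the $e_i$ commute with $\Gamma$. Hence $\mu\otimes\nu$ has an irreducible summand
$$\pi=\lambda\boxtimes\xi\boxtimes\pi_1\boxtimes\dots\boxtimes\pi_t$$
with $\pi^{H_0}\ne0$ and $\pi_i\ne1$ for all $i\in J$. It occurs in $\C[\Gamma/H_0]$, which is a $\Gamma$-submodule of $\C[G/H]$. So it occurs in the restriction of some constituent $\tau$.

Since $\lambda\ne1$, we have $\Ker(\tau)\cap L=1$ by Step 1. Let $M$ be a minimal normal subgroup of $G$ not contained in $L$. If $M$ is abelian, it lies in $V$, and $\xi$ is non-trivial on $M$ by Step 2. If not, $M$ is a product of some of the $T_i$, and one of these has $i\in J$, again by Step 2. In both cases $\tau$ is non-trivial on $M$. Thus $\tau$ is faithful.
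\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\sigma$ be a constituent such that $S:=K(\sigma)$ is simple. By Theorem \ref{crit}, no $K(\tau)$ is zero, so
\begin{equation}\label{key}
\text{\em every constituent $\tau$ with $K(\tau)\subset S$ is trivial on $N_S$.}
\end{equation}

Choose a constituent $\tau$ whose kernel is contained in $\Ker(\sigma)$ and is minimal. We have $K(\tau)\subset S$, hence $N_S\subset\Ker(\tau)$ by (\ref{key}). By Proposition \ref{kernel}, $N_S$ is solvable.

By Proposition \ref{red}.b), we can find $s$ such subvarieties $S_1,\dots,S_s$ which generate $A$. Then $N_A=N_{S_1}\cdots N_{S_s}$ (\ref{m2}) is a product of solvable normal subgroups, and $G/N_A$ is abelian. This proves a).

For b), we may assume $f=a_X$ (Proposition \ref{red}.c)). Let $\sigma$ and $S$ be as above. We can choose prime divisors $D_1,\dots,D_r$, with $r\le s-1$, along which $\sigma$ ramifies and whose common stabilizer has neutral component $S$. Let $M_j$ be the normal subgroup generated by the inertia groups of $D_j$. A constituent which is non-trivial on all the $M_j$ satisfies $K(\tau)\subset S$, hence is trivial on $N_S$.

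For $g_j\in M_j$, consider the element
$$u=(1-g_1)\cdots(1-g_r)\in\C[G].$$
It kills every representation which is trivial on some $M_j$, so $u\cdot\C[\Omega]$ consists of $N_S$-invariant functions. The average of $u$ over all choices of the $g_j$ acts on $\sigma$ as the identity. Hence $u\cdot\delta_x\ne0$ for some choice of $u$ and some $x\in\Omega$, where $\delta_x$ is the characteristic function of $x$.

The support of $u\cdot\delta_x$ has at most $2^r$ elements and is a union of orbits of $N_S$. Since $N_S$ is normal, all its orbits have the same size, which is therefore at most $2^{s-1}$. The orbits of $N_A=N_{S_1}\cdots N_{S_s}$ then have at most $2^{s(s-1)}$ elements. But $N_A$ is transitive on $\Omega$ by \ref{m1}.
\end{proof}

\section{Every solvable group occurs}\label{sex}

We first describe the basic examples. They are due to Ein and Lazarsfeld for $q=2$ (\cite{el}, Example 1.13), and to Debarre, Jiang, and Lahoz for $q$ prime (\cite{djl}).

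\begin{exam}\label{eel}
Let $q$ be a prime power and let $M_0,\dots,M_q$ be the lines in the plane $V=\F_q^2$. For each $i$, let $F_i\to S_i$ be a ramified Galois cover of a simple abelian variety, with group $M_i$. Let $\Gamma$ be the kernel of the sum map $M_0\times\dots\times M_q\tto V$. Let $X$ be a desingularization of
$$(F_0\times\dots\times F_q)/\Gamma,$$
which is a $V$-cover of $A=S_0\times\dots\times S_q$. The branch divisor is ample, so $X$ is of general type.

Fix a non-trivial character $\psi$ of $(\F_q,+)$. Every character of $V$ can be written as $\psi\circ\ell$, with $\ell$ an $\F_q$-linear form, hence is trivial on some $M_i$. Since $N_{S_i}\subset M_i$, Theorem \ref{crit} gives $\chi(X)=0$. We call $X$ an {\em Ein--Lazarsfeld variety over $\F_q$}.
\end{exam}

When $q$ is prime, one of the factors $S_i$ may be replaced with an arbitrary primitive variety. Iterating this gives a converse to Theorem \ref{main}.a).

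\begin{theo}\label{univ}
A finite group embeds in the monodromy group of the Albanese mapping of a primitive variety if and only if it is solvable. For a non-trivial solvable group of order $p_1\cdots p_k$, with the $p_i$ prime, there is such a variety of dimension $1+p_1+\dots+p_k$.
\end{theo}

The inductive step is the following. We write $\F_p\wr G=\F_p^\Omega\rtimes G$ for the wreath product, which acts on $\Omega\times\F_p$.

\begin{lemm}\label{step}
Let $f:X\to A$ be primitive, with $G=N_A$, and let $p$ be a prime. There is a primitive morphism $f^+:X^+\to A^+$, with $\dim(X^+)=\dim(X)+p$, whose monodromy group $G^+$ has the following properties. It is equal to $N_{A^+}$. It contains $\F_p\wr G$, and this subgroup has an orbit isomorphic to $\Omega\times\F_p$ in a general fiber of $f^+$.
\end{lemm}

\begin{proof}
Let $a\in A$ be general, with preimages $x_1,\dots,x_d$. Choose two sections of a sufficiently ample line bundle on $X$. The first has smooth zero divisor and vanishes at $x_1$ but not at $x_2,\dots,x_d$. The second vanishes at none of these points. Let $u$ be their ratio, let $D'$ be the component through $x_1$ of the zero divisor of the first, and set $D=f(D')$.

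The divisor $D'$ is ample, since it is the whole zero divisor if $\dim(X)\ge2$. So it meets the preimage of every coset of a non-zero abelian subvariety. Hence the prime divisor $D$ has finite stabilizer.

Let $Y\to A$ be the cover with function field $\C(X)(u^{1/p})$. Its monodromy group $W$ is a subgroup of $\F_p\wr G$ which surjects onto $G$. Looking near $a$, we see that the inertia along $D$ is generated by an element of $\F_p^\Omega$ with exactly one non-zero coordinate. Hence $W=\F_p\wr G$, and $W$ is generated by inertia groups.

Decompose
$$\C[\Omega\times\F_p]=\bigoplus_{j\in\F_p}\tau_j$$
according to the characters of $\F_p$. We have $\tau_0=\C[\Omega]$. For $j\ne0$, the group $\F_p^\Omega$ acts on $\tau_j$ by $d$ distinct characters, which $G$ permutes transitively, so $\tau_j$ is irreducible. It ramifies along $D$, so
\begin{equation}\label{tauj}
K(\tau_j)=0\quad\text{for }j\ne0.
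\end{equation}

For each $t\in\{0,\dots,p-1\}$, choose an elliptic curve $E_t$ and a rational function $v_t$ on $E_t$ with a simple zero. Let $C_t\to E_t$ be the cover defined by $v_t^{1/p}$. Set $A^+=A\times\prod_tE_t$, and let $X^+\to A^+$ be a smooth model of the field
$$\C\Bigl(X\times\prod_tE_t\Bigr)(\alpha,\beta),\qquad\alpha^p=\prod_tv_t,\qquad\beta^p=u\prod_tv_t^{\,t}.$$

This cover is dominated by $Y\times\prod_tC_t$, whose monodromy group is $W\times\F_p^p$. A general fiber of $f^+$ is $\Omega^+=(\Omega\times\F_p)\times\F_p$, where the last two coordinates record the choices of $\beta$ and $\alpha$. The group $W$ acts on $\Omega\times\F_p$, and $(c_t)\in\F_p^p$ translates the last two coordinates by $\sum tc_t$ and $\sum c_t$. The action is transitive, and $G^+$ is the image of $W\times\F_p^p$. All the assertions on $G^+$ follow.

It remains to prove that $f^+$ is primitive. Let $\zeta$ be a primitive $p$th root of unity, and let $\eps_{i,j}$ be the character $(c_t)\mapsto\zeta^{\sum(i+jt)c_t}$ of $\F_p^p$. Then
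$$\C[\Omega^+]=\bigoplus_{i,j\in\F_p}\tau_j\boxtimes\eps_{i,j}.$$
For an irreducible summand $\tau$ of $\tau_j$, we have, by \ref{m2},
$$K(\tau\boxtimes\eps_{i,j})=K(\tau)\times\prod_{t\,:\,i+jt=0}E_t.$$
\begin{itemize}
\item If $j\ne0$, this is the single curve $E_t$ with $t=-i/j$, by (\ref{tauj}). Every $t$ occurs.
\item If $j=0$, then $\tau$ is a constituent of $f$. We get an abelian variety which contains $K(\tau)\ne0$, and which is equal to it when $i\ne0$.
\end{itemize}
So $\chi(X^+)=0$ by Theorem \ref{crit}. The simple abelian varieties in this list generate $A^+$, hence $f^+$ is primitive by Proposition \ref{red}.b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
One implication is Theorem \ref{main}.a). For the other, number the $p_i$ according to a composition series, starting from the top. By the theorem of Kaloujnine and Krasner (\cite{kk}), the group embeds in the iterated wreath product $W_k$, where $W_0=1$ acts on a point and $W_i=\F_{p_i}\wr W_{i-1}$ acts on $\Lambda_i=\F_{p_1}\times\dots\times\F_{p_i}$.

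The identity of an elliptic curve is a primitive morphism. Starting from it, apply Lemma \ref{step} with the primes $p_1,\dots,p_k$. We get primitive morphisms $f_i:X_i\to A_i$, with monodromy groups $G_i$.

Suppose that $G_{i-1}$ contains $W_{i-1}$, with an orbit isomorphic to $\Lambda_{i-1}$. Then $\F_{p_i}\wr G_{i-1}$, hence $G_i$, contains $\F_{p_i}^{\Lambda_{i-1}}\rtimes W_{i-1}=W_i$, with an orbit isomorphic to $\Lambda_i$. By induction, $G_k$ contains $W_k$.

Since $G_k=N_{A_k}$, the morphism $f_k$ factors through no non-trivial isogeny. It is therefore the Albanese mapping (Proposition \ref{red}.c)). Since $A_k$ is not simple, the fibers over cosets of simple abelian subvarieties have $\chi>0$. So $X_k$ is of general type by \ref{m3}.
\end{proof}

\begin{rema}\label{rex}
Taking $p_1=p_2=2$, we get a primitive fivefold whose Albanese mapping has degree $16$ and whose monodromy group contains $\F_2\wr\F_2^2$, of order $64$. So this mapping is not Galois. One component of its branch divisor comes from an irreducible ample divisor on a product of three elliptic curves. Hence, even after an isogeny, the mapping is not dominated by a product of covers of simple abelian varieties.

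Applying the theorem to the symmetric group on three letters, we get an example where $N_A$ is not nilpotent. The proof of Theorem \ref{main}.a) then shows that the group $L$ of Proposition \ref{kernel} need not be nilpotent.
\end{rema}

\section{The minimal case}\label{smin}

Following \cite{djl}, we say that a primitive variety $X$ is {\em minimal} if, in any factorization $X\dra Y\to\Alb(X)$ of $a_X$ with $X\dra Y$ dominant and $Y$ of general type, the first map is birational.

\begin{theo}\label{min}
Let $X$ be a minimal primitive variety. There are a prime power $q$, simple abelian varieties $S_0,\dots,S_q$, and an isogeny $S_0\times\dots\times S_q\to\Alb(X)$, such that the induced \'etale cover of $X$ is birational to an Ein--Lazarsfeld variety over $\F_q$.
\end{theo}

Hence these varieties are found inside every variety of general type and of maximal Albanese dimension with $\chi=0$, in the following sense.

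\begin{coro}\label{minor}
Let $X$ be of general type with $\chi(X)=0$, and let $f:X\to A$ be generically finite onto its image. For some abelian subvariety $K\subset A_f$, an abelian \'etale cover of $X_K$ dominates an Ein--Lazarsfeld variety of the same dimension over some finite field.
\end{coro}

\begin{proof}
Consider all factorizations $X_K\dra Y\to z+K$, where the first map is dominant, $Y$ is of general type, and $\chi(Y)=0$. They exist by Proposition \ref{red}.a). They correspond to certain subgroups of $G_K$ containing $H\cap G_K$, which do not depend on $z$.

Choose one with $\dim(K)$ minimal, and then with $Y\to z+K$ of minimal degree. The fibers $Y_{K'}$ are of general type and are dominated by the $X_{K'}$, so $Y$ is primitive. By (\ref{sum}), every intermediate cover also has $\chi=0$, so $Y$ is minimal. Now apply the theorem to $Y$.
\end{proof}

\begin{proof}[Proof of the theorem]
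Take $f=a_X$. The group $G$ is solvable by Theorem \ref{main}. The product $V$ of its minimal normal subgroups is therefore abelian.

If $M$ is a minimal normal subgroup, $HM\ne H$, so $\widetilde X/HM$ is not of general type. By \ref{m3}, we can choose a simple abelian subvariety $S_M$ with
\begin{equation}\label{sm}
1\ne N_{S_M}\subset\core(HM).
\end{equation}

\medskip\noindent{\bf Step 1.} {\em Let $W\subset V$ be a normal subgroup of $G$ on which no constituent is faithful. Then $A=\sum_{M\subset W}S_M$ and $W$ is transitive on $\Omega$.}

Set $K=\sum_{M\subset W}S_M$. Each constituent $\tau$ is trivial on some minimal normal subgroup $M\subset W$, hence on $\core(HM)$. So $K(\tau)$ contains $S_M$. Theorem \ref{crit} gives $\chi(X_K)=0$, hence $K=A$. By (\ref{sm}) and \ref{m2}, we get $N_A\subset HW$, so that $G=HN_A=HW$.

\medskip\noindent{\bf Step 2.} {\em We have $N_A=V\isom\F_q^2$. The minimal normal subgroups of $G$ are the lines $M$ of $V$, and $N_{S_M}=M$.}

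No constituent $\tau$ is faithful, because $N_{K(\tau)}\ne1$. So Step 1 applies to $V$, which is transitive and abelian, hence simply transitive. Thus $G=V\rtimes H$, where $V$ is a faithful semisimple $H$-module, and every character of $V$ occurs in $\C[\Omega]$.

Call a character of a submodule $W\subset V$ {\em generic} if it is non-trivial on every simple submodule of $W$. Such a character exists if and only if some constituent is faithful on $W$. Hence $V$ has no generic character, whereas, by Step 1, every proper submodule has one.

A product of generic characters of the isotypic components of $V$ would be generic. So $V$ is isotypic, and it is not simple. For a simple submodule $M$, the group $H$ then acts faithfully on $V/M$, which means that $\core(HM)=M$. By (\ref{sm}), we get $N_{S_M}=M$, and by Step 1, $N_A=V$.

It follows that $H\isom G/N_A$ is abelian. The subring of $\End(V)$ that it generates is then a finite field $\F_q$, and the submodules of $V$ are the $\F_q$-subspaces. We saw in Example \ref{eel} that a plane has no generic character. Therefore $V$ is a plane.

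\medskip\noindent{\bf Step 3.} {\em End of the proof.}

After base change by the isogeny with group $G/N_A$, the morphism $f$ is birationally a Galois cover with group $V$. Let $M_0,\dots,M_q$ be the lines of $V$. The corresponding simple abelian subvarieties $S_0,\dots,S_q$ generate $A$ and satisfy $N_{S_i}=M_i$.

If a prime branch divisor is not $S_i$-invariant, its inertia group lies in $M_i$. Since $M_i\cap M_j=0$ for $i\ne j$, each prime branch divisor is invariant under all the $S_j$ but one. Each index is the exceptional one for some divisor, because $N_{S_i}\ne1$. So no $S_i$ is contained in the sum of the others, and $\prod S_i\to A$ is an isogeny.

After base change by this isogeny, the cover is \'etale over a product $\prod U_i$ of open subsets $U_i\subset S_i$. It is given by the sum of homomorphisms $\rho_i:\pi_1(U_i)\to V$. The image of $\Ker(\pi_1(U_i)\to\pi_1(S_i))$ by $\rho_i$ is $M_i$, so $\rho_i$ induces a homomorphism $\pi_1(S_i)\to V/M_i$. We kill the latter by an isogeny. Then $\rho_i$ defines a ramified $M_i$-cover $F_i\to S_i$, and our cover is birational to $(F_0\times\dots\times F_q)/\Gamma$.
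\end{proof}

\section{Fundamental groups}\label{spi}

The degree bound of Theorem \ref{main} applies to all \'etale covers at once. This determines the algebraic fundamental group up to finite index.

\begin{theo}\label{pi}
A primitive variety $X$ has a connected finite \'etale cover $X'$ such that $a_{X'}$ induces an isomorphism of algebraic fundamental groups.
\end{theo}

\begin{proof}
By Proposition \ref{red}.c) and d), every connected finite \'etale cover $X'$ of $X$ is primitive, with Albanese variety isogenous to $\Alb(X)$. By Theorem \ref{main}.b), we can choose $X'$ with $\deg(a_{X'})$ maximal.

Let $X''\to X'$ be a connected finite \'etale cover. The variety $X'\times_{\Alb(X')}\Alb(X'')$ is connected, because $\pi_1(X')\to\pi_1(\Alb(X'))$ is surjective. Moreover, $X''$ is an \'etale cover of it, of degree $\deg(a_{X''})/\deg(a_{X'})\le1$. So every such cover $X''$ comes from an isogeny.
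\end{proof}

Recall that $X$ has {\em large algebraic fundamental group} if the normalization of every irreducible curve in $X$ has fundamental group with infinite image in $\pi_1^{\rm alg}(X)$ (\cite{ko2}). We will use a theorem of Sawin (\cite{djl}, Appendix), which relies on \cite{ps}: a smooth projective variety of general type with a finite morphism to an abelian variety has non-zero topological Euler characteristic.

\begin{coro}\label{large}
Let $X$ be a smooth projective variety of general type and of maximal Albanese dimension, with large algebraic fundamental group. Then $\chi(X)>0$.
\end{coro}

\begin{proof}
Assume $\chi(X)=0$. The hypotheses pass to the fibers $X_K$ and to \'etale covers. By Proposition \ref{red} and Theorem \ref{pi}, we may assume that $X$ is primitive and that $f=a_X:X\to A$ induces an isomorphism of algebraic fundamental groups. Then $f$ contracts no curves, hence is finite.

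Each constituent $\tau$ defines a local system on the complement of its branch divisor $\Delta_\tau$. Let $\cL_\tau$ be its (underived) direct image on $A$. Since $X$ is normal and $f$ is finite, $f_*\C_X$ is a direct sum of sheaves $\cL_\tau$.

The divisor $\Delta_\tau$ is invariant under the connected group $K(\tau)$, so the dimension of the stalks of $\cL_\tau$ is constant on the cosets of $K(\tau)$. Since $K(\tau)\ne0$, each level set of this function has Euler characteristic $0$. Hence so does $\cL_\tau$. The topological Euler characteristic of $X$ is therefore $0$, which contradicts Sawin's theorem.
\end{proof}

We close with what these arguments leave open.

\begin{qu}
Is the topological fundamental group of a primitive variety virtually abelian? Does Corollary \ref{large} hold without the assumption on the Albanese dimension? The weak inequality $\chi(X)\ge0$ was proved by Deng and Wang when $\pi_1(X)$ has a generically large linear representation (\cite{dw}).
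\end{qu}

\end{document}
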